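\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Xin}{X^{\mathrm{in}}}
\newcommand{\Xout}{X^{\mathrm{out}}}

\begin{document}
\title{A Morse index theorem for harmonic surfaces, and the index of harmonic tori in the $3$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
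We show that the Morse index of a harmonic map from a closed Riemann surface of any genus to a compact Lie group or symmetric space is a count of conjugate points, as it is for a geodesic. The conjugate points lie in the unit disc of the spectral parameter. They are determined by the cohomology of the associated family of flat connections, and so is the nullity. For tori we evaluate the count in two ways. In every target, the index plus half the nullity, averaged over flat twists, is exactly $\frac1{4\pi}\int\Ric(df,df)$. In $\S^3$ we express the index and the nullity through the spectral curve and its two differentials, for every spectral genus and with singular curves allowed. These formulae restrict the places where spaces of different spectral genus can meet.
\end{abstract}

\section{Introduction}

This paper concerns the second variation of energy at a harmonic map $f$ from a closed Riemann surface $M$ to a compact Lie group or symmetric space. Our principal example is that of tori in $\S^3$, which Hitchin~\cite{Hit} encoded by a hyperelliptic spectral curve, two differentials and a line bundle. Carberry and Ogilvie studied the deformations of these data~\cite{CO19} and described the moduli space in spectral genus zero and one~\cite{CO20}. They proposed to continue to higher spectral genus and to find out how the spaces of different genus are joined. To first order these are questions about the Jacobi operator. Its kernel governs where families can meet, and its Morse index can change only where the kernel jumps. Hitchin showed how to read the energy from the spectral data. We do the same for the index and the nullity, by a mechanism that works for every genus of $M$ and every such target.

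Earlier work on the index mostly relies on symmetry or on twistor constructions. For tori there are computations for homogeneous maps~\cite{Pac} and estimates for surfaces of revolution~\cite{RS}. Rossman~\cite{Ros} bounded the index of a constant mean curvature torus from below in terms of its spectral genus. For two-spheres in $\S^{2n}$ there are the bounds of Karpukhin~\cite{Kar} and of Ball and Madnick~\cite{BM}. In higher genus, Karpukhin and Schulz~\cite{KS} exploit finite symmetry groups, and Ejiri and Shoda~\cite{ES} compute the index of triply periodic minimal surfaces by a reduction to linear algebra. A general source of negative directions, used by Eells and Wood~\cite{EW} and by Micallef and Moore~\cite{MM}, is the space of holomorphic sections of the pulled back tangent bundle. This gives a lower bound, and our theorem identifies what that bound leaves out.

A harmonic map determines a family of flat connections
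\begin{equation}\label{eq:family}
d_\zeta=\nabla+\zeta^{-1}\Phi-\zeta\Phi^*,\qquad \zeta\in\C^\times,
\end{equation}
which are unitary for $|\zeta|=1$~\cite{Hit,Uhl}. The $(0,1)$ part $d''_\zeta=\nabla''-\zeta\Phi^*$ is defined on the whole open unit disc $D$. The simplest illustration of our result comes from a map of a torus onto a closed geodesic. In a suitable line bundle one has $\nabla=d$ and $\Phi=\varphi\,dz$ with $\varphi$ constant. On a Fourier mode with $\partial_{\bar z}$-eigenvalue $\kappa$, the Jacobi operator acts by $4(|\kappa|^2-|\varphi|^2)$, while $d''_\zeta$ acts by $\kappa-\zeta\bar\varphi$. So the mode is unstable exactly when it becomes holomorphic for some $\zeta\in D$.

Our results are as follows. Let $Z$ be the finite-dimensional space of one-forms $\omega=\omega'+\omega''$ such that $\zeta^{-1}\omega'+\omega''$ is $d_\zeta$-closed for every $\zeta$. Let $Z_+\subset Z$ be a maximal subspace on which $\|\omega''\|\ge\|\omega'\|$. Call $\zeta$ \emph{conjugate} if the $(0,1)$ parts of $Z_+$ fail to span the first Dolbeault cohomology of $d''_\zeta$. In {\bf Theorem~\ref{thm:index}} we prove, for any closed $M$ and any compact Lie group, that
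\[
\ind f=\text{the number of conjugate points in $D$, with multiplicity.}
\]
A graded form of the theorem covers symmetric spaces, the area index of closed minimal surfaces in $\S^3$, and the number of Laplace eigenvalues below $2$ on minimal surfaces in $\S^n$. {\bf Theorem~\ref{thm:nullity}} computes the nullity. No symmetry or nondegeneracy is assumed.

When $M$ is a torus, the Jacobi operator may be twisted by a flat unitary line bundle $L$. {\bf Theorem~\ref{thm:average}} shows that for all these targets the semiclassical approximation is exact on average:
\[
\int\Big(\ind_L f+\tfrac12\nul_L f\Big)\,dL=\frac1{4\pi}\int_M\Ric(df,df).
\]
For a torus in $\S^3$ of spectral genus $g$, {\bf Theorem~\ref{thm:tori}} gives
\[
\ind f=N-2\ell_D-(g+1)+\nu,\qquad \nul f=g+2+2\ell+m .
\]
Here $N$ is the number of lattice points covered by an abelian integral on the part of the spectral curve over $D$. The integer $\ell$ counts the values of $\zeta$ at which the holonomy is $\pm I$, and $\ell_D$ counts those in $D$. The integers $\nu$ and $m$ lie between $0$ and $g+1$ and come from a linear interpolation problem at the branch points.

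The idea behind the proofs is that the Hessian is the Schur--Cohn form of the pencil $d''_\zeta$. Counting the eigenvalues of a matrix polynomial in the disc by the inertia of such a form is classical; see Lerer and Tismenetsky~\cite{LT}. Our pencils are in general nowhere invertible, and the space $Z_+$ is what repairs this. The first identity of Lemma~\ref{lem:orth} is the second variation formula of~\cite{MM}. The recursion used in Theorem~\ref{thm:index} is adapted from the one for polynomial Killing fields~\cite{PS,BFPP}, and the expansion in Section~\ref{sec:average} is modelled on Quillen's~\cite{Qui}.

We leave two things open. When $M$ has genus at least two the count is exact, but we do not reduce it to a closed formula. And we do not decide whether the union of the spaces of all spectral genera is connected.

Section~\ref{sec:index} proves the general theorems. Section~\ref{sec:average} treats twisted tori, and Section~\ref{sec:tori} treats tori in $\S^3$. The last section returns to the homogeneous tori of~\cite{CO20} and draws consequences for the moduli space and for higher genus. Before starting, we record the spectral theorem for operator pencils~\cite[Theorem~IV.1.1]{GGK}.

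\begin{thm}\label{thm:pencil}
Let $A,B:X\to X'$ be bounded operators between Banach spaces, with $A-\zeta B$ invertible for $|\zeta|=1$. Then
\[
\Pi=-\frac1{2\pi i}\oint_{|\zeta|=1}(A-\zeta B)^{-1}B\,d\zeta
\]
is a projection. If $\Xin$ is its image and $\Xout$ its kernel, then $X'=B\Xin\oplus A\Xout$, and $A$ and $B$ respect the splittings. The operator $B$ is invertible on the first summand and $A$ is invertible on the second. Both $B^{-1}A$ on $\Xin$ and $A^{-1}B$ on $\Xout$ have spectral radius less than one.
\end{thm}

\section{The Index Theorem}\label{sec:index}

We handle all targets together by working with the linear data that a harmonic map induces. There are three stages. In Part~\ref{sub:decomp} we embed the Hessian twice, with opposite signs, in the space of one-forms. In Part~\ref{sub:conj} we use this to count the negative directions. Part~\ref{sub:null} deals with the kernel.

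A \emph{harmonic triple} consists of a Hermitian bundle $V$ over $M$, a unitary connection $\nabla$, and a skew-Hermitian one-form $\phi=\Phi-\Phi^*$ with $\Phi$ of type $(1,0)$, such that all the connections~\eqref{eq:family} are flat. Its Jacobi form is
\[
J(v,w)=\int_M\langle\nabla v,\nabla w\rangle-\langle\phi v,\phi w\rangle .
\]
This form is conformally invariant and has finite index and nullity. The triple is \emph{real} if it is the complexification of real data. It is \emph{graded} if there is an orthogonal splitting $V=V_0\oplus V_1$ whose summands are preserved by $\nabla$ and exchanged by $\phi$. In that case $J=J_0\oplus J_1$. The following standard examples are all real.
\begin{enumerate}
\item[(a)] Let $f$ be a harmonic map to a compact Lie group $G$ with a bi-invariant metric. Take $V=M\times\mathfrak g^\C$, $\phi=\frac12\ad(f^{-1}df)$ and $\nabla=d+\phi$. Then $J$ is the Hessian of the energy.
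\item[(b)] Let $f$ be a harmonic map to a compact symmetric space $G/H$, with the metric induced by an invariant inner product on $\mathfrak g$. Split $M\times\mathfrak g^\C$ by the symmetry at $f(x)$, so that $V_1=f^*T(G/H)^\C$. Write $d=\nabla-\phi$ as a sum of diagonal and off-diagonal parts. Then $J_1$ is the Hessian of the energy.
\item[(c)] Let $f$ be a harmonic map to $\S^n$, and do the same with $M\times\C^{n+1}$ and $V_0=\C f$. Then $J_0(u,u)=\int|du|^2-|df|^2|u|^2$.
\item[(d)] Let $M$ be a minimal surface in $\S^3$, and let $S$ be its shape operator plus the identity. Take $V_0$ trivial and $V_1=TM^\C$, with the Levi-Civita connection, and let $\phi$ send $1\in V_0$ to $S$. Then $J_0$ is the second variation of area.
\end{enumerate}

\subsection{An Orthogonal Decomposition}\label{sub:decomp}

Let $X$ be the space of $W^{1,2}$ sections of $V$, and let $K\subset X$ be the kernel of $J$. Let $\Omega=\Omega'\oplus\Omega''$ be the space of $V$-valued $L^2$ one-forms, split by type. We give $\Omega$ the indefinite Hermitian form
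\[
[\alpha,\beta]=\langle\alpha'',\beta''\rangle_{L^2}-\langle\alpha',\beta'\rangle_{L^2}.
\]
Up to a constant factor this is the integral of the wedge product. Orthogonality in $\Omega$ will always refer to this form. Define
\[
r_0v=\nabla''v+\Phi v,\qquad r_\infty v=\Phi^*v-\nabla'v,\qquad
\delta_\zeta=r_0-\zeta r_\infty=d''_\zeta+\zeta d'_\zeta .
\]

\begin{lem}\label{lem:orth}
For all $v,w\in X$,
\[
[r_0v,r_0w]=\tfrac12J(v,w),\qquad [r_\infty v,r_\infty w]=-\tfrac12J(v,w),\qquad [r_0v,r_\infty w]=0 .
\]
\begin{proof}
For $|\zeta|=1$ the connection $d_\zeta$ is flat and unitary. By Stokes' theorem, $[\delta_\zeta v,\delta_\zeta w]=[d_\zeta v,d_\zeta w]=0$. Comparing Fourier coefficients in $\zeta$ gives the third identity, and shows that the first two left hand sides have sum zero. By the definitions, their difference is $J(v,w)$.
\end{proof}
\end{lem}

Let $Z$ be the orthogonal complement of $r_0X+r_\infty X$. For $|\zeta|=1$ we have
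\begin{equation}\label{eq:closed}
[\omega,\delta_\zeta w]=[\zeta^{-1}\omega'+\omega'',d_\zeta w].
\end{equation}
Hence $\omega\in Z$ exactly when $\zeta^{-1}\omega'+\omega''$ is $d_\zeta$-closed for all $\zeta$, as in the introduction. This is the elliptic system
\[
\nabla'\omega''=\Phi^*\wedge\omega',\qquad \nabla''\omega'=-\Phi\wedge\omega'',
\]
so $Z$ is finite-dimensional. By Lemma~\ref{lem:orth}, the space $r_0K+r_\infty K$ lies in $Z$, and it is orthogonal to $Z$.

\begin{lem}\label{lem:decomp}
Let $X^\circ\subset X$ be the $L^2$ complement of $K$. There is an orthogonal decomposition $\Omega=r_0X^\circ\oplus r_\infty X^\circ\oplus Y$ with $Y$ finite-dimensional. Moreover $Z$ is the orthogonal complement of $r_0K+r_\infty K$ in $Y$.
\begin{proof}
The form $J$ identifies $X^\circ$ with its antidual. So for each $\beta\in\Omega$ there are unique $v,\tilde v\in X^\circ$, depending continuously on $\beta$, with
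\[
[\beta,r_0w]=\tfrac12J(v,w),\qquad [\beta,r_\infty w]=-\tfrac12J(\tilde v,w)\qquad(w\in X^\circ).
\]
By Lemma~\ref{lem:orth}, $\beta-r_0v-r_\infty\tilde v$ lies in the orthogonal complement $Y$ of $r_0X^\circ+r_\infty X^\circ$. The description of $Z$ is immediate, and it shows that $Z$ has finite codimension in $Y$.
\end{proof}
\end{lem}

\subsection{Conjugate Points}\label{sub:conj}

Choose a subspace $Z_+\subset Z$ that is maximal among those on which $[\,,]$ is nonnegative. By maximality it contains the radical of $Z$, and hence $r_0K+r_\infty K$. Let $Z_+''$ be its projection to $\Omega''$; this projection is injective.

A point $\zeta\in\C$ is \emph{conjugate} if $d''_\zeta X+Z''_+\ne\Omega''$. Write $\cO(\cdot)$ for the sheaf of holomorphic functions of $\zeta$ with values in a given space. The \emph{multiplicity} of a conjugate point is the length at that point of
\[
\cC=\cO(\Omega'')\big/\big(d''_\zeta\,\cO(X)+\cO(Z''_+)\big).
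\]

For a graded triple, let $\epsilon$ act as $(-1)^j$ on $V_j$. Give degree $j$ to the forms with $\omega''$ in $V_j$ and $\omega'$ in $V_{1-j}$. Then $r_0$ preserves degrees and $r_\infty$ reverses them. So $Z=Z_0\oplus Z_1$, and we choose $Z_+=Z_{+,0}\oplus Z_{+,1}$ accordingly.

\begin{thm}\label{thm:index}
For any harmonic triple over a closed Riemann surface, there is no conjugate point on the unit circle, and $\ind J$ is the number of conjugate points in $D$, counted with multiplicity.

If the triple is graded, then $y(\zeta)\mapsto\epsilon y(-\zeta)$ acts on the sections of $\cC$ over $D$, and $\ind J_j$ is the dimension of its eigenspace for the eigenvalue $(-1)^{j+1}$.
\begin{proof}
Since $r_0K+r_\infty K\subset Z_+$, the pencil $d''_\zeta=\nabla''-\zeta\Phi^*$ induces a Fredholm pencil
\begin{equation}\label{eq:reduced}
A-\zeta B:X/K\to\Omega''/Z''_+ .
\end{equation}
Here $B$ is compact, and the cokernel sheaf is $\cC$. We first show that~\eqref{eq:reduced} is invertible for $|\zeta|=1$.

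Suppose that $d''_\zeta v=\omega''$ with $\omega\in Z_+$. Then $\beta=\delta_\zeta v-\omega$ has type $(1,0)$, so
\[
-\|\beta\|^2=[\beta,\beta]=[\omega,\omega]\ge0 .
\]
Thus $\delta_\zeta v=\omega\in Z$. Pairing with $r_0X$ gives $v\in K$. This proves injectivity.

Suppose next that $\beta\in\Omega''$ is $L^2$-orthogonal to $d''_\zeta X+Z''_+$. Then it is orthogonal to $\delta_\zeta X+Z_+$ for $[\,,]$. Write $\beta=r_0v+r_\infty\tilde v+y$ as in Lemma~\ref{lem:decomp}. The form $y$ is orthogonal to $Z_+$, and in particular to $r_0K+r_\infty K$. So $y\in Z$, and $[y,y]\le0$ by the maximality of $Z_+$. Orthogonality to $\delta_\zeta X^\circ$ gives $v=-\bar\zeta\tilde v$. Therefore
\[
\|\beta\|^2=[\beta,\beta]=\tfrac12J(v,v)-\tfrac12J(\tilde v,\tilde v)+[y,y]=[y,y]\le0 .
\]
The range is closed, so this proves surjectivity.

Theorem~\ref{thm:pencil} now gives $X/K=\Xin\oplus\Xout$, and $\Xin$ is finite-dimensional because $B$ is compact. Over $D$, the sheaf $\cC$ is isomorphic to the cokernel of $B^{-1}A-\zeta$ on $\Xin$. Its sections are represented uniquely by constants in $B\Xin$. It remains to show that $\dim\Xin=\ind J$.

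Suppose that $Av_{n+1}=Bv_n$. This means that $r_0v_{n+1}-r_\infty v_n-\omega$ has type $(1,0)$ for some $\omega\in Z_+$. Its three terms are mutually orthogonal, so
\[
\tfrac12J(v_{n+1},v_{n+1})-\tfrac12J(v_n,v_n)+[\omega,\omega]\le0 .
\]
Hence $J$ does not increase along the recursion. If $v_0\in\Xout$, then $v_n=(A^{-1}B)^nv_0$ solves the recursion and tends to zero, so $J(v_0,v_0)\ge0$. If $v_0\in\Xin$, then $v_{-n}=(B^{-1}A)^nv_0$ solves it and tends to zero, so $J(v_0,v_0)\le0$.

A negative definite subspace meets $\Xout$ trivially, which gives $\ind J\le\dim\Xin$. The form $J$ is nondegenerate on $X/K$, so it has a positive definite subspace of codimension $\ind J$. This meets $\Xin$ trivially, which gives the reverse inequality.

In the graded case $\epsilon$ commutes with $A$ and anticommutes with $B$. The substitution $\zeta\mapsto-\zeta$ shows that it commutes with $\Pi$. The last paragraph, applied in each degree, gives $\dim\Xin_j=\ind J_j$. Finally, $B\Xin_j$ takes values in $V_{1-j}$.
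\end{proof}
\end{thm}

\subsection{The Nullity}\label{sub:null}

Let $X^*$ be the antidual of $X$, and put $\delta^\dagger_\zeta\beta=\zeta[\beta,r_0\,\cdot\,]-[\beta,r_\infty\,\cdot\,]$. By~\eqref{eq:closed} this is a constant multiple of $d''_\zeta\beta'+\zeta d'_\zeta\beta''$. We obtain a complex of sheaves on $\C\mathrm P^1$,
\begin{equation}\label{eq:complex}
X\otimes\cO(-1)\xrightarrow{\ \delta_\zeta\ }\Omega\otimes\cO\xrightarrow{\ \delta^\dagger_\zeta\ }X^*\otimes\cO(1).
\end{equation}
Over $\C^\times$ it is the de Rham complex of $d_\zeta$. Let $\cH^0$ and $\cH^1$ be its first two cohomology sheaves.

\begin{thm}\label{thm:nullity}
The sheaves $\cH^0$ and $\cH^1$ are coherent, the natural map $Z\to H^0(\cH^1)$ is surjective, and
\[
\nul J=h^1\big(\cH^0(-1)\big)+h^0\big(\cH^1(-1)\big).
\]
\begin{proof}
By Lemma~\ref{lem:decomp}, the complex~\eqref{eq:complex} is a direct sum of two complexes. The first is built from $X^\circ$. Its maps are $v\mapsto(v,-\zeta v)$ and $(v,\tilde v)\mapsto\frac12J(\zeta v+\tilde v,\cdot)$, so it is exact. The second is the complex of vector bundles
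\[
K\otimes\cO(-1)\to Y\otimes\cO\to K^*\otimes\cO(1).
\]
Let $\mathcal B$ be the image of its first map and $\mathcal Z$ the kernel of its second. Then $\mathcal B\subset Z\otimes\cO\subset\mathcal Z$ and $H^0(\mathcal Z)=Z$. There are exact sequences
\[
0\to\cH^0\to K\otimes\cO(-1)\to\mathcal B\to0,\qquad 0\to\mathcal B\to\mathcal Z\to\cH^1\to0 .
\]
The first gives $H^1(\mathcal B)=0$, and then the second gives the surjectivity.

Now twist by $\cO(-1)$. Neither $\mathcal B(-1)$ nor $\mathcal Z(-1)$ has sections, since both lie in $Y\otimes\cO(-1)$. The first sequence gives $\dim K=h^1(\cH^0(-1))+h^1(\mathcal B(-1))$. The map $H^1(\mathcal B(-1))\to H^1(\mathcal Z(-1))$ factors through $H^1(Z\otimes\cO(-1))=0$. So the second sequence gives $h^1(\mathcal B(-1))=h^0(\cH^1(-1))$.
\end{proof}
\end{thm}

It follows that the index also depends only on cohomology. The form on $Z$ is the cup product of $d_\zeta$ for any $\zeta$ on the unit circle. The sheaf $\cC$ is the quotient of the Dolbeault cohomology by the image of the subsheaf of $\cH^1$ that $Z_+$ generates.

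\section{Domains of Genus One}\label{sec:average}

Write $\sigma(J)=\ind J+\frac12\nul J$. In this section we express $\sigma$ as the trace of a projection and evaluate that trace on a torus. For an ungraded triple the subscript $j$ should be ignored.

\begin{lem}\label{lem:regular}
Suppose that the triple is real and that $d''_\zeta:X\to\Omega''$ is invertible for $|\zeta|=1$. Let $\Pi$ be the projection of Theorem~\ref{thm:pencil} for the pencil $d''_\zeta$. Then the rank of $\Pi$ on sections of $V_j$ is $\sigma(J_j)$.
\begin{proof}
Let $|\zeta|=1$. By conjugation, $d'_\zeta$ is also invertible. Given $\omega\in Z$, choose $v$ with $d''_\zeta v=\omega''$. Then $\omega-\delta_\zeta v$ has type $(1,0)$ and is orthogonal to $\delta_\zeta X$, so it vanishes. As before, $v\in K$. Thus $\delta_\zeta:K\to Z$ is bijective, the form vanishes on $Z$, and $Z_+=Z$.

The pencil $d''_\zeta$ is therefore an extension of~\eqref{eq:reduced} by the finite pencil $\delta_\zeta:K\to Z$, and the ranks of the projections add. The quotient contributes $\ind J_j$. Since $\overline{r_0v}=-r_\infty\bar v$, conjugation carries the root space of the finite pencil at $\zeta$ to its root space at $1/\bar\zeta$. Conjugation also preserves the grading. So the finite pencil contributes $\frac12\nul J_j$.
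\end{proof}
\end{lem}

Now let $M=\C/\Gamma$ and $\Phi=\varphi\,dz$. The potential of $J$ is $W=2(\varphi\varphi^*+\varphi^*\varphi)$. Its trace on the relevant summand is $\Ric(df,df)$ in examples (a) and (b), and $|df|^2$ in example (c). For a flat unitary line bundle $L$, let $J^L$ be the Jacobi form of $V\otimes L$. Let $dL$ be the Haar probability measure on the torus of such bundles.

\begin{thm}\label{thm:average}
For a real harmonic triple over a torus, the function $L\mapsto\sigma(J^L_j)$ is locally constant outside a closed set of measure zero, and
\[
\int\sigma(J_j^L)\,dL=\frac1{4\pi}\int_M\tr\big(W|_{V_j}\big).
\]
\begin{proof}
For $|\zeta|=1$, the flat bundle $(V,d_\zeta)$ is a sum of flat unitary line bundles. Let $\mathcal S$ be the set of all line bundles that occur as $\zeta$ runs over the circle. It is closed and invariant under conjugation. The joint spectrum of two commuting unitary matrices depends on them in a Lipschitz manner. So $\mathcal S$ can be covered by $O(1/t)$ discs of radius $t$, and it has measure zero.

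For $L\notin\mathcal S$, Lemma~\ref{lem:regular} applies to the real triple $V\otimes(L\oplus\bar L)$. Conjugation gives $\sigma(J^L_j)=\sigma(J_j^{\bar L})$. So $2\sigma(J^L_j)$ is the trace of $\Pi$ in degree $j$. In particular it is locally constant.

On a nontrivial flat line bundle with character $\rho$, the inverse of $\partial_{\bar z}$ has kernel $G_\rho(x-y)$ in a parallel frame. Here $G_\rho$ is the unique meromorphic function with multiplier $\rho$, poles only on $\Gamma$, and expansion
\[
G_\rho(x)=\frac1{\pi x}+e(\rho)+O(x).
\]
Uniqueness gives $G_{\bar\rho}(x)=-G_\rho(-x)$, so $e(\bar\rho)=-e(\rho)$. The number $e(\rho)$ is the integral of $G_\rho$ against a fixed radial bump function. By Fourier series it is therefore $O(1/\operatorname{dist}(\rho,1))$. Hence $e$ is integrable, with mean zero.

Let $\rho_a$ be the characters of $d_\zeta$ on $V\otimes(L\oplus\bar L)$, and let $p_a$ be the corresponding projections. Near the diagonal, the kernel of $(d''_\zeta)^{-1}$ is
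\[
\frac{T_\zeta(x,y)}{\pi(x-y)}+\sum_ae(\rho_a)\,p_a(y)+O(|x-y|),
\]
where $T_\zeta$ is parallel transport. In a local frame with $\nabla=d+C'dz+C''d\bar z$,
\[
T_\zeta(x,y)=1-(x-y)(C'+\zeta^{-1}\varphi)-\overline{(x-y)}(C''-\zeta\varphi^*)+O(|x-y|^2).
\]
The contour integral defining $\Pi$ removes the terms that are polynomial in $\zeta$, and these include all the terms that are discontinuous at $x=y$. So $\Pi$ has a continuous kernel, with
\[
\Pi(y,y)=\frac1\pi\varphi\varphi^*-\frac1{2\pi i}\oint\sum_ae(\rho_a)\,p_a\,\varphi^*\,d\zeta .
\]
Since $\Pi$ has finite rank, its trace is the integral of its trace on the diagonal.

As $L$ varies with $\zeta$ fixed, each $\rho_a$ is translated by $L^{\pm1}$ and $p_a$ is unchanged. By Fubini's theorem the second term has average zero. The first contributes $\frac2\pi\int\tr(\varphi\varphi^*|_{V_j})$. Reality gives $\bar\varphi=-\varphi^*$, and so $\tr(W|_{V_j})=4\tr(\varphi\varphi^*|_{V_j})$.
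\end{proof}
\end{thm}

\section{Spectral Curves of Arbitrary Genus}\label{sec:tori}

In this section $f$ is a harmonic map from $M=\C/(\Z+\tau\Z)$ to $\S^3=\mathrm{SU}(2)$, with the triple of example (a). We assume that $f$ is neither constant nor a branched conformal cover of a great sphere. In Part~\ref{sub:data} we construct the spectral curve and put the family of connections in a local normal form. In Part~\ref{sub:invariants} we define the integers that enter the formulae. In Part~\ref{sub:formulae} we compute $\cH^1$ and $\cC$.

\subsection{A Local Normal Form}\label{sub:data}

The section $f^{-1}f_z$ has no zeroes. If $f$ is not weakly conformal, this is because its Hopf differential is a nonzero constant. If $f$ is weakly conformal, the holomorphic quadratic differential given by the second fundamental form vanishes at any branch point. It would then vanish identically, which we have excluded.

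For $|\zeta|=1$ the holonomy lies in an abelian subgroup of $\mathrm{SU}(2)$, so $V$ has a nonzero parallel section, which lies in $K$. Hence $\cH^0$ is a nonzero subbundle of $K\otimes\cO(-1)$. An element of its fibre at $\zeta=0$ is holomorphic and commutes with $f^{-1}f_z$, so it is a constant multiple of $f^{-1}f_z$. Thus $\cH^0$ is a line bundle, and we define $g$ by $\cH^0\cong\cO(-g-2)$.

This line bundle is generated by a polynomial $\xi(\zeta)$ of degree $g+1$ with $\delta_\zeta\xi(\zeta)=0$. For each $\zeta\in\C$ the section $\xi(\zeta)$ has no zeroes on $M$. After rescaling we may assume that $\xi(\zeta)=\zeta^{g+1}\overline{\xi(1/\bar\zeta)}$.

Put $(x,y)=-\frac12\tr xy$ on $\mathfrak{sl}_2\C$. The polynomial $a(\zeta)=(\xi,\xi)$ is constant on $M$. On the unit circle $a=\zeta^{g+1}|\xi|^2$, so $a$ has exactly $g+1$ zeroes in $D$. The curve of eigenvalues of $\xi$,
\[
\Sigma:\quad\eta^2=-a(\zeta),
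\]
is Hitchin's spectral curve in its Killing field presentation; see~\cite{McI}. It has arithmetic genus $g$ and may be singular. Maps onto a geodesic have $g=-1$. Let $\mu_1,\mu_2$ be the eigenvalues of the $\mathrm{SL}_2\C$ holonomies along $1$ and $\tau$ on the $\eta$-eigenline. The differentials of the spectral data are $\Theta^l=d\log\mu_l$.

\begin{lem}\label{lem:normal}
Let $\zeta_0\in\C$. There is a gauge transformation $M\to\mathrm{SO}(3,\C)$, holomorphic in $\zeta$ near $\zeta_0$, after which $\xi$ is constant on $M$ and
\[
\delta_\zeta=\bar\partial+\zeta\partial+(u''d\bar z+u'dz)\ad\xi ,
\]
where $u'$ and $u''$ are holomorphic functions of $\zeta$. It can be chosen so that $d''_{\zeta_0}$ is invertible on the nonconstant Fourier modes.
\begin{proof}
The section $\xi(\zeta_0)$ takes values in the orbit of one nonzero vector $\xi_*$. The stabiliser of $\xi_*$ is $\exp(\C\ad\xi_*)$, which is isomorphic to $\C$ if $a(\zeta_0)=0$ and to $\C^\times$ otherwise. In the first case there is no obstruction to gauging $\xi(\zeta_0)$ to $\xi_*$. In the second case the obstruction is the degree of an eigenline bundle of $\ad\xi$. This bundle is flat for nearby $\zeta\neq0$, so its degree is zero.

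By the implicit function theorem, a further gauge transformation, holomorphic in $\zeta$, moves $\xi(\zeta)$ into a line through $\xi_*$ transverse to the orbit. The function $x\mapsto(x,x)$ is a local coordinate on this line. So $\xi(\zeta)$ is now constant on $M$.

Since $\delta_\zeta\xi=0$, the connection form is $(h''+h')\ad\xi$ for scalar forms $h''$ and $h'$. Flatness says that $\zeta\partial h''+\bar\partial h'=0$. Write $h''=u''d\bar z+\bar\partial t$ and gauge by $\exp(-t\ad\xi)$. The new $h'$ is holomorphic, and hence constant.

Finally, suppose that $d''_{\zeta_0}$ is singular on a nonconstant mode $e^{i\theta}$. The eigenvalues of $\ad\xi$ are $0$ and $\pm2\eta$. So $\eta(\zeta_0)\ne0$, and $i\theta_{\bar z}=\pm2\eta u''$ at $\zeta_0$. One of the single-valued gauge transformations $\exp(\pm i\theta\ad\xi/2\eta)$ then makes $u''(\zeta_0)=0$.
\end{proof}
\end{lem}

We always use a gauge with this last property. The function $u''$ is not identically zero. Indeed $\ker d''_\zeta$ is one-dimensional at almost every point of the unit circle, and hence outside a discrete subset of $\C$. Also $u'(0)\ne0$, because $\Phi\neq0$.

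\subsection{Invariants of the Spectral Data}\label{sub:invariants}

In the normal form, modulo $\pi i\Z$,
\[
\log\mu_1=-\eta(\zeta^{-1}u'+u''),\qquad\log\mu_2=-\eta(\tau\zeta^{-1}u'+\bar\tau u'').
\]
With these branches we have
\begin{equation}\label{eq:chi}
\begin{aligned}
\chi&:=\frac{\log\mu_2-\tau\log\mu_1}{\pi i}=\frac{\tau-\bar\tau}{\pi i}\,\eta u'',\\
\tilde\chi&:=\frac{\log\mu_2-\bar\tau\log\mu_1}{\pi i}=-\frac{\tau-\bar\tau}{\pi i}\,\eta\zeta^{-1}u'.
\end{aligned}
\end{equation}
So $\chi$ is a well-defined holomorphic map to $\C/(\Z+\tau\Z)$ from the part of $\Sigma$ over $\C$, including the points over $\zeta=0$.

\medskip\noindent\emph{Lattice points.} If $\chi\neq0$ over $\zeta_0$, put $n(\zeta_0)=0$. Otherwise take the local lift of $\chi$ that vanishes there, and let $n(\zeta_0)$ be the order of $\chi^2$ as a function of $\zeta$. Let $N=\sum_{\zeta\in D}n(\zeta)$. For nonsingular $\Sigma$ this is simply the number of zeroes of $\chi$ over $D$.

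The eigenvalues of $\partial_{\bar z}$ form the lattice $\frac{2\pi i}{\tau-\bar\tau}(\Z+\tau\Z)$. So in our gauge, $\chi$ lies in $\Z+\tau\Z$ over $\zeta_0$ only if $\eta u''$ vanishes there. Hence, with orders taken at $\zeta_0$,
\begin{equation}\label{eq:n}
n(\zeta_0)=\ord a+2\ord u''.
\end{equation}

\medskip\noindent\emph{Trivial holonomy.} For $\zeta_0\ne0$, let $\ell(\zeta_0)$ be the largest integer $l$ such that both holonomy matrices are $\pm I+O((\zeta-\zeta_0)^l)$. Put $\ell(0)=0$. Then
\begin{equation}\label{eq:ell}
\ell(\zeta_0)=\min(\ord u',\ord u'').
\end{equation}
To see this for $\zeta_0\neq0$, suppose first that the holonomy at $\zeta_0$ is $\pm I$. Then $\chi=0$, so $\eta u''=0$. If $\eta=0$, the holonomies are exponentials of multiples of a nonzero nilpotent matrix, which forces $u'=u''=0$. If $\eta\neq0$ and $u''=0$, then $\eta\zeta_0^{-1}u'$ and $\tau\eta\zeta_0^{-1}u'$ both lie in $\pi i\Z$, which forces $u'=0$. Conversely, where $u'$ and $u''$ both vanish, \eqref{eq:ell} follows by expanding the exponentials.

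Let $\ell$ be the sum of $\ell(\zeta)$ over $\C$, and $\ell_D$ its sum over $D$. The connections $d_{\pm1}$ are trivial, so $\ell\ge2$.

\medskip\noindent\emph{Interpolation.} Near a zero $\alpha\in D$ of $a$, take the branches of $\log\mu_l$ that are odd under $\eta\mapsto-\eta$. These are the branches used in~\eqref{eq:chi}. Define the meromorphic function
\[
s=-\zeta\tilde\chi/\chi=u'/u'',
\]
and write $s=b'/b''$, where $b'$ and $b''$ are holomorphic with no common zero at $\alpha$.

For a polynomial $c$ of degree at most $k$, put $c^\sharp(\zeta)=\zeta^k\overline{c(1/\bar\zeta)}$. Let $k$ be the least integer for which some $c\ne0$ satisfies
\begin{equation}\label{eq:interp}
b''c^\sharp\equiv b'c\pmod a\qquad\text{at every zero of $a$ in $D$.}
\end{equation}
At a simple zero $\alpha$ this says that $c^\sharp(\alpha)=s(\alpha)c(\alpha)$. These are $2g+2$ real linear conditions on $2k+2$ real unknowns, so $k\le g+1$. Put $m=g+1-k$, and let $\nu$ be the number of zeroes of $c$ in $D$. The theorem below shows that $\nu$ does not depend on the choice of $c$.

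\subsection{The Index and the Nullity}\label{sub:formulae}

\begin{thm}\label{thm:tori}
Let $f$ be a harmonic map from a torus to $\S^3$ that is neither constant nor a branched conformal cover of a great sphere. Then
\[
\ind f=N-2\ell_D-(g+1)+\nu,\qquad\nul f=g+2+2\ell+m .
\]
\begin{proof}
To a form $\beta$ we associate the pair $(c'',c')$ of averages over $M$ of $(\beta_{\bar z},\xi)$ and $(\beta_z,\xi)$. Since $\delta_\zeta\xi=0$, this defines a map $\cH^1\to\cO(g+1)^2$. Let $\cN$ be its image.

\emph{The local structure of $\cH^1$.} Fix $\zeta_0\in\C$, let $R$ be the local ring there, and use Lemma~\ref{lem:normal}. On the nonconstant modes $d''_\zeta$ is invertible, so they contribute nothing to $\cH^1$ or to $\cC$. The constant mode is $R^3$. Since $\xi(\zeta_0)\ne0$, the pairing $(\cdot,\xi):R^3\to R$ is surjective, and its kernel $\xi^\perp$ is free of rank two. The map $\ad\xi$ has kernel $R\xi$ and image $\xi^\perp$.

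By~\eqref{eq:ell} we may write $(u'',u')=h\,(b'',b')$, where $h=(\zeta-\zeta_0)^{\ell(\zeta_0)}$ and $b'',b'$ generate $R$. The cocycles are the pairs $(x'',x')$ with $b'x''-b''x'\in R\xi$. The coboundaries are the pairs $h\,(b''y,b'y)$ with $y\in\xi^\perp$.

Because $a\not\equiv0$, we have $R\xi\cap\xi^\perp=0$. So the kernel of $\cH^1\to\cN$ is
\begin{equation}\label{eq:torsion}
\{(b''y,b'y):y\in\xi^\perp\}\big/\{h\,(b''y,b'y):y\in\xi^\perp\}.
\end{equation}
This is the torsion of $\cH^1$, and it has length $2\ell(\zeta_0)$. The image is
\[
\cN_{\zeta_0}=\{(c'',c')\in R^2:\ b'c''\equiv b''c'\pmod a\},
\]
as one sees by changing basis so that $(b'',b')=(1,0)$. Its colength is $\ord a$.

\emph{The bundle $\cN$.} Complex conjugation, together with $\zeta\mapsto1/\bar\zeta$, preserves the complex~\eqref{eq:complex}. On pairs it acts by $(c'',c')\mapsto(c'^\sharp,c''^\sharp)$. So the structure at $\infty$ mirrors that at $0$, and $\cN$ has total colength $2g+2$ in $\cO(g+1)^2$. Hence $\cN$ has degree zero, and $\cN\cong\cO(m')\oplus\cO(-m')$ for some $m'\geq0$.

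The sections of $\cN(k-g-1)$ are pairs of polynomials of degree at most $k$. The antilinear involution above, with $\sharp$ taken in degree $k$, acts on them. If there is a nonzero section then there is a nonzero invariant one, which has the form $(c,c^\sharp)$. Conversely, by symmetry, such a pair is a section as soon as it satisfies~\eqref{eq:interp}. Therefore $m'=m$, and a minimal solution $(c,c^\sharp)$ spans a subbundle $\cO(m)\subset\cN$.

Theorem~\ref{thm:nullity} now gives
\[
\nul f=h^1(\cO(-g-3))+2\ell+h^0(\cN(-1))=(g+2)+2\ell+m .
\]

\emph{The space $Z_+$.} Take $|\zeta|=1$ with $\ell(\zeta)=0$. Then $H^1(d_\zeta)$ is spanned by $\xi\,dz$ and $\xi\,d\bar z$. For $\omega\in Z$, the class of $\zeta^{-1}\omega'+\omega''$ is represented by $a^{-1}\xi\,(\zeta^{-1}c'dz+c''d\bar z)$. Since $|\xi|^2=|a|$,
\[
[\omega,\omega]=C\,\frac{|c''(\zeta)|^2-|c'(\zeta)|^2}{|a(\zeta)|}
\]
for a constant $C>0$. So the form on $Z$ is pulled back through the surjection $Z\to H^0(\cN)$.

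Let $Z_+$ be the preimage of the space of polynomial multiples of $(c,c^\sharp)$ in $H^0(\cN)$. The form vanishes on $Z_+$. If $m>0$, then $Z_+=Z$. If $m=0$, then $H^0(\cN)$ has signature $(1,1)$ and we have taken the preimage of a null line. In both cases $Z_+$ is a maximal nonnegative subspace. Because $Z\to H^0(\cH^1)$ is surjective, the subsheaf of $\cH^1$ generated by $Z_+$ is spanned by the torsion and a lift of $(c,c^\sharp)$.

\emph{The conjugate points.} Let $\zeta_0\in D$, and let $(x'',x')$ be a local lift of $(c,c^\sharp)$, so that $(x'',\xi)=c$. By~\eqref{eq:torsion},
\[
\cC_{\zeta_0}=R^3\big/\big(b''\xi^\perp+Rx''\big).
\]
As $c\not\equiv0$, pairing with $\xi$ gives an exact sequence
\[
0\to\xi^\perp/b''\xi^\perp\to\cC_{\zeta_0}\to R/cR\to0 .
\]
By~\eqref{eq:n} and~\eqref{eq:ell}, the multiplicity of $\zeta_0$ is therefore
\[
2\ord b''+\ord c=n(\zeta_0)-\ord a-2\ell(\zeta_0)+\ord c .
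\]
Summing over $D$ and applying Theorem~\ref{thm:index} completes the proof.
\end{proof}
\end{thm}

\section{Corollaries}

All the integers in Theorem~\ref{thm:tori} are determined by $\Sigma$, $\Theta^1$ and $\Theta^2$. Indeed $\tau$ is the ratio of the principal parts of the differentials, and $\mu_l=1$ over $\zeta=1$. So neither the index nor the nullity depends on the line bundle.

Consider the homogeneous tori, for which $g=0$. By the formulae of~\cite[Section~2]{CO20}, we may take $u'$ and $u''$ to be constants of equal modulus, with $\eta^2$ a multiple of $(\zeta-\alpha)(1-\bar\alpha\zeta)$. Then $s$ is a constant of modulus one, so $k=0$, $m=1$ and $\nu=0$. Away from $\alpha$, both $\mu_l$ have modulus one only if $|\zeta|=1$, so $\ell_D=0$. The map $\chi$ is a multiple of $\eta$, and it embeds the part of $\Sigma$ over $D$ as the interior of an oval in $\C$. Thus the index is the number of nonzero lattice points inside this oval, and the nullity is $3+2\ell$. For the Clifford torus the lattice is $\Z[i]$ and the oval is the circle through $\pm1\pm i$. This gives index $4$ and nullity $7$.

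We now turn to the way in which spaces of different spectral genus meet. Convergence below is smooth convergence of the map together with convergence of $\tau$.

\begin{cor}
Suppose that harmonic tori of spectral genus $g'$ converge to a torus $f$ as in Theorem~\ref{thm:tori}. Then
\[
g\le g'\le g+m+2(\ell-2).
\]
If $m=0$ and $\ell=2$, then every harmonic torus near $f$ has the same spectral genus, index and nullity as $f$.
\begin{proof}
Normalise the polynomials $\xi$ of the approximating tori in $L^2$. Their coefficients are Jacobi fields, so a subsequence converges to a nonzero polynomial solution for $f$ of degree at most $g'+1$. This gives $g\le g'$.

The approximating tori have nullity at least $g'+6$, and the nullity is upper semicontinuous. This gives the second inequality. If $m=0$ and $\ell=2$, the nullity is therefore constant near $f$, and so the index is too.
\end{proof}
\end{cor}

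Next, let $f_n$ be the lift of a harmonic torus $f$ to $\C/n\Gamma$.

\begin{cor}
In any compact Lie group or symmetric space,
\[
\lim_{n\to\infty}\frac{\ind f_n+\frac12\nul f_n}{n^2}=\frac1{4\pi}\int_M\Ric(df,df).
\]
If $f$ is as in Theorem~\ref{thm:tori} and has energy $E(f)$, then $\ind f_n/n^2\to E(f)/\pi$.
\begin{proof}
The Jacobi form of $f_n$ is the direct sum of the forms $J^L$ with $L^n$ trivial. By Theorem~\ref{thm:average}, the bounded function $\sigma(J^L)$ is Riemann integrable, and the first claim follows.

For the second, it is enough to show that the closed set of $L$ with $\nul J^L>0$ has measure zero. If $L\notin\mathcal S$ belongs to this set, then the finite pencil in Lemma~\ref{lem:regular} has an eigenvalue $\zeta$. By conjugation we may assume $\zeta\in D$. Then $V\otimes L^{\pm1}$ has a nonzero section killed by $\delta_\zeta$. For $\zeta=0$ this would make $L$ trivial, but the trivial bundle lies in $\mathcal S$. So $L$ has holonomy $(\mu_1^2,\mu_2^2)$ at some point of $\Sigma$ where $|\mu_1|=1$. As $\mu_1$ is nowhere locally constant, these points lie on countably many analytic arcs. Finally, $\Ric(df,df)=2|df|^2$ in $\S^3$.
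\end{proof}
\end{cor}

We finish with two consequences for surfaces of arbitrary genus $\gamma$. In the first, the term $\zeta=0$ is the lower bound that comes from holomorphic sections of the pulled back tangent bundle.

\begin{cor}
For every harmonic triple,
\[
\ind J\ge\sum_{\zeta\in D}\big(\dim\ker d''_\zeta-\dim\ker\delta_\zeta\big).
\]
\begin{proof}
If $d''_\zeta v=0$, then Lemma~\ref{lem:orth} gives $(1-|\zeta|^2)J(v,v)=-2\|\delta_\zeta v\|^2$. So $v\in K$ only if $\delta_\zeta v=0$. Each summand is therefore at most the dimension of the kernel of~\eqref{eq:reduced} at $\zeta$, which is at most the multiplicity of $\zeta$.
\end{proof}
\end{cor}

\begin{cor}
For a real graded triple in which $V_j$ has rank $n_j$,
\[
\big|2\sigma(J_0)-2\sigma(J_1)-(n_0-n_1)(1-\gamma)\big|\le(n_0+n_1)\gamma .
\]
\begin{proof}
The operator $A$ of~\eqref{eq:reduced} is invertible on $\Xout$, and it maps $\Xin_j$ to $B\Xin_{1-j}$. So its Fredholm index in degree $j$ is $\ind J_j-\ind J_{1-j}$. The real bundle $V_j$ has degree zero, so the Riemann--Roch theorem gives
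\[
\ind J_j-\ind J_{1-j}=n_j(1-\gamma)-\nul J_j+\dim Z_{+,j}.
\]
Subtracting the two equations shows that the quantity to be estimated is $\dim Z_{+,0}-\dim Z_{+,1}$.

Conjugation maps $Z_0$ onto $Z_1$ and reverses the sign of the form, so their radicals have equal dimension. The difference is therefore bounded by the largest dimension of a positive definite subspace of $Z$. Such a subspace embeds isometrically in $H^1(d_1)$. By Hodge theory its dimension is at most $\dim H^{0,1}(d_1)\le(n_0+n_1)\gamma$.
\end{proof}
\end{cor}

For any harmonic map $M\to\S^2$, examples (b) and (c) give the same triple. So $\sigma$ for the Hessian of the energy differs from $\sigma$ for the scalar form $\int|du|^2-|df|^2u^2$ by an amount bounded in terms of the genus alone, however large the energy is.

\end{document}
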